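# EXISTENCE AND CONSTRUCTION OF ORTHOGONAL ARRAYS OF INDEX UNITY WITH POLYNOMIALLY MANY FACTORS

Claude

*Autonomous unpublished manuscript*

An orthogonal array of strength $t$ and index unity is an $n^t$-run fraction of an $n^k$ factorial in which every $t$ factors form a complete factorial. For $t=2$, a theorem of Chowla, Erdős and Straus shows that $k$ can be as large as a fixed power of $n$, whatever the prime factors of $n$. This paper proves the same for every strength: the array exists whenever $n\ge k^{C}$, where $C$ depends only on $t$. New levels are adjoined to a polynomial array by Hermite interpolation, and *disjoint subspaces* of a finite field keep the resulting corrections from overlapping. The array can also be made to contain prescribed runs.

**1. Introduction.** Orthogonal arrays of index unity have the smallest run size possible for their strength. They are equivalent to maximum distance separable codes over an arbitrary alphabet [see, e.g., Hedayat, Sloane and Stufken (1999)]. Let $f(n,t)$ be the largest number of $n$-level factors in such an array of strength $t\ge2$. Bush (1952a) showed that $f(n,t)\le n+t-1$, and that $f(n,t)\ge n$ when $n$ is a prime power. The product construction of Bush (1952b) covers other $n$, but it is limited by the smallest prime power in the factorization of $n$.

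For $t=2$, this limitation was removed by Chowla, Erdős and Straus (1960), who proved that $f(n,2)$ grows at least as a power of $n$. Better exponents were found by Wilson (1974) and Beth (1983), among others. Much less is known for $t\ge3$. Arrays of strength three with five or six factors were constructed by Ji and Yin (2010). Blanchard (1995) proved that $f(n,t)\to\infty$ for each $t$, and this also follows from the general existence theory of Keevash (2018). Neither proof gives a threshold for $n$ that is polynomial in $k$. The arrays of Kuperberg, Lovett and Peled (2017) and Harvey and Sahami (2024) allow arbitrary $n$ and $k$, but their index is larger than one. To our knowledge, it has remained open for every $t\ge3$ whether $f(n,t)$ is bounded below by a power of $n$.

In this article, we show that for each $t\ge 2$ there is a constant $c(t)>0$ such that

$$f(n,t)\ge n^{c(t)}\qquad\text{for all } n\ge2. \tag{1}$$

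Together with Bush's upper bound, this determines $\log f(n,t)$ up to a factor depending only on $t$.

The approach has parallels in Ranjan, Bingham and Dean (2009). They prevent several stages of randomization from overlapping by giving each stage its own member of a family of disjoint subspaces, and they meet prescribed requirements by relabelling a fixed template. Here, disjoint subspaces are given to the corrections made to an array, and a template is relabelled to contain prescribed runs. Several ideas come from design theory. Section 3 extends the product construction of Wilson (1974). Embedding by replacement of subdesigns goes back to Ganter (1971). The two exchange steps in Section 4.2 are those of Keevash (2014, 2024), and the descending induction in Section 5 is modelled on the cover-down method of Glock, Kühn, Lo and Osthus (2023). The point of the present construction is that all of these steps can be carried out exactly, at a cost polynomial in $k$.

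Notation is set out in the next section. Section 3 reduces the problem to a few small arrays, called ingredients. Two completion theorems are proved in Section 4 and used in Section 5 to construct the ingredients. The main theorem is proved in Section 6, and Section 7 contains concluding remarks.

**2. Partial arrays.** Fix integers $k>t\ge1$, and regard the levels of different factors as distinct objects. A *combination* is a set of levels with at most one from each factor. It is a *run* if it has size $k$, and a *cell* if it has size $t$. A run *covers* the cells that it contains.

For a family $\mathcal R$ of runs, let $\partial\mathcal R(e)$ be the number of its runs that cover the cell $e$. The operator $\partial$ extends linearly to signed sums of runs, and a set of cells is identified with its indicator function. The family is a *partial array* if $\partial\mathcal R\le1$. It is an $OA(t,k,n)$ if each factor has $n$ levels and $\partial\mathcal R=1$.

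EXAMPLE 1. Let $\lambda_1,\ldots,\lambda_k$ be distinct elements of $GF(Q)$. As $g$ ranges over the polynomials of degree less than $t$, the runs $(g(\lambda_1),\ldots,g(\lambda_k))$ form an $OA(t,k,Q)$ [Bush (1952a)]. The same is true of the polynomials $\gamma x^t+g$, for any fixed $\gamma$.

Two operations are used repeatedly. The levels of each factor may be *relabelled*, so an array can always be made to contain one given run. Also, a subfamily of runs may be *replaced* by any other family that covers the same cells.

Throughout, $q$ is a prime larger than $k$. The letter $C$ denotes a positive constant that depends only on $t$ and may change from one occurrence to the next.

**3. Adjoining new levels.** Wilson's construction inflates each level of a master array and adjoins each new symbol along the master runs through one level of an extra factor. For $t\ge3$, this would cover many times a cell that contains the same new symbol twice. We avoid the difficulty by counting multiplicities.

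Let $S$ be a finite set of symbols. Suppose that each factor has a set $X$ of $m$ *ordinary* levels, together with one *special* level for each $s\in S$. A *type* is a function $a$ from $S$ to the nonnegative integers. Types are ordered pointwise, and $|a|=\sum_s a(s)$. The type of a combination records how often each symbol occurs in it.

DEFINITION 1. An $(m,a)$-*ingredient* is a family of runs, each of type at most $a$, that covers every cell of type at most $a$ exactly once.

If $a(s)=t$ for all $s$, an $(m,a)$-ingredient is an $OA(t,k,m+|S|)$.

Now fix $a$, and let $\lambda_1,\ldots,\lambda_k$ and $\mu_s$ $(s\in S)$ be distinct elements of $GF(Q)$. For a type $b$, put $h_b(x)=\prod_s(x-\mu_s)^{b(s)}$. For a monic polynomial $g$ of degree $t$, define the type $b_g$ by

$$b_g(s)=\min\{a(s),\ \text{multiplicity of }\mu_s\text{ as a root of }g\}.$$

Thus $|b_g|\le t$. Give each factor the ordinary levels $X\times GF(Q)$, and keep the special levels unchanged. A combination lies in the *fiber* of $g$ if its type is at most $b_g$ and each of its ordinary levels, in factor $l$ say, belongs to $X\times\{g(\lambda_l)\}$.

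LEMMA 1. *Every cell of type at most $a$ lies in exactly one fiber. Consequently, if $(m,b)$-ingredients exist for all $b\le a$ with $|b|\le t$, then an $(mQ,a)$-ingredient exists for every prime power $Q\ge k+|S|$.*

PROOF. A cell of type $b\le a$ has $t-|b|$ ordinary levels. It lies in the fiber of $g$ exactly when $g=h_bp$, where $p$ is monic of degree $t-|b|$ and takes prescribed values at $t-|b|$ of the $\lambda_l$. There is exactly one such $p$. For the second statement, place an $(m,b_g)$-ingredient in the fiber of each $g$. □

EXAMPLE 2. Take $t=3$, a single symbol and $a=3$. The numbers of monic cubics with $b_g=0,1,2,3$ are $Q^3-Q^2$, $Q^2-Q$, $Q-1$ and $1$. The corresponding ingredients have $m^3$, $m^3+3m^2$, $m^3+3m^2+3m$ and $(m+1)^3$ runs. The total is $(mQ+1)^3$, as required for an $OA(3,k,mQ+1)$.

However large $S$ is, each fiber involves at most $t$ symbols. It is therefore enough to construct the ingredients with $|a|\le t$, for a common value of $m$ that is polynomial in $k$.

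**4. Existence of completions.** Section 4.1 deals with arrays that contain prescribed runs, and Section 4.2 with arrays that omit prescribed cells. The results hold for all $k>t\ge1$.

4.1. *Prescribed runs.* We begin with runs that have few levels in common.

LEMMA 2. *Let $\mathcal R$ be a family of $M\ge1$ runs, each with a distinguished cell called its root. Suppose that the roots are distinct, and that a level of a run outside its root belongs to no other run. Then $\mathcal R$ is contained in an $OA(t,k,Q)$ for every prime power $Q>kM^2$.*

PROOF. Assign a variable over $GF(Q)$ to each level that occurs in a root. For each run, let $g$ be the polynomial of degree less than $t$ that interpolates the variables of its root. Assign $g(\lambda_l)$ to the level of this run in each factor $l$ outside the root. By Lagrange's formula, $g(\lambda_l)$ is a linear form in which all $t$ variables of the root have nonzero coefficients.

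Such a form contains no variable of factor $l$, and different roots have different sets of variables. Hence, distinct levels of the same factor receive distinct forms. There are at most $kM^2<Q$ such pairs of levels, and fewer than $Q$ hyperplanes cannot cover a vector space over $GF(Q)$. Some choice of values therefore separates all the pairs. This identifies $\mathcal R$ with part of the array in Example 1. □

Fix a run $z$. For each cell of $z$, form a run that has this cell as its root and new levels elsewhere. Applying Lemma 2 to these $\binom kt$ runs gives an $OA(t,k,w)$ with $w=q^{2t+1}$. We call this array the *template* $\mathcal B$, and we call the $\binom kt$ runs its *near runs*. The template has two properties.

(T1) Each near run has exactly $t$ levels in $z$, and every other run has fewer.

(T2) A level outside $z$ belongs to at most one near run.

THEOREM 1. *A partial array with $M\ge1$ runs is contained in an $OA(t,k,N)$ for every power $N$ of $q$ with $N>kM^2w$.*

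PROOF. Let $X$ be a set of size $Q=N/w$. Replace each level $y$ of the template by the set $X\times\{y\}$. Identify the levels of the partial array in factor $l$ with distinct elements of $X\times\{z_l\}$. For each template level $y$ outside $z$, give each run $R$ of the partial array its own element of $X\times\{y\}$. Each $R$ then has a copy $\mathcal B(R)$ of the template, with $R$ in the role of $z$.

Fix a run $B\in\mathcal B$, and consider its $M$ copies. By (T1), there is a set of $t$ factors that includes all those at which $B$ agrees with $z$. Take the cells on these factors as roots. If $B$ is a near run, the roots are distinct because the given runs form a partial array. Otherwise, they are distinct because each has a level used by only one copy. Levels outside the roots are also used by only one copy. By Lemma 2 and relabelling, the $M$ copies lie in an $OA(t,k,Q)$ on the levels $X\times\{y\}$, $y\in B$.

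The union of these arrays over $B\in\mathcal B$ is an $OA(t,k,N)$ that contains every $\mathcal B(R)$. Since $k>t$, no two of the subarrays $\mathcal B(R)$ share a run. Replace each $\mathcal B(R)$ by an array on the same levels that contains $R$. □

4.2. *Prescribed omissions.* A set of cells that is covered exactly by runs must satisfy the following condition.

DEFINITION 2. An integer-valued function $Z$ on the cells is *divisible* if, for each combination $e$ of size $t-1$, the sum of $Z(e\cup\{y\})$ over the levels $y$ of a factor not occurring in $e$ is the same for all such factors.

The next lemma is a standard fact about signed arrays [cf. Ray-Chaudhuri and Singhi (1988)]. The proof is included for the sake of the bound.

LEMMA 3. *If $Z$ is divisible, then $Z=\sum\pm\,\partial R$, where the sum has at most $4^t\sum_e|Z(e)|$ terms and runs may be repeated.*

PROOF. Let $e$ be a combination of size at most $t$, and let $I$ be a set of $t$ factors that includes those of $e$. Consider the sum of $Z$ over the cells on $I$ that contain $e$. By divisibility, this sum is unchanged when one factor of $I$ outside $e$ is exchanged for another. It is therefore independent of $I$, and we denote it by $Z(e)$.

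Choose a level $0$ of each factor, and let $R_e$ be the run that extends $e$ by zero levels. For $e$ with no zero level, put

$$\Omega_e=\sum_{e'\subseteq e}(-1)^{|e|-|e'|}R_{e'}.$$

On the cells of $I$, the function $\partial\Omega_e$ vanishes unless $I$ includes all factors of $e$. In that case, it is the tensor product of $\delta_y-\delta_0$ for $y\in e$ with $\delta_0$ on the remaining factors of $I$, where $\delta_y$ is the indicator of $y$. A function $F$ on the levels of one factor satisfies

$$F=\Bigl(\sum_yF(y)\Bigr)\delta_0+\sum_{y\ne0}F(y)(\delta_y-\delta_0).$$

Applying this in each factor of $I$ gives $Z=\sum_eZ(e)\,\partial\Omega_e$. The bound follows because each cell has $2^t$ subsets and each $\Omega_e$ has at most $2^t$ terms. □

We can now prove the main result of this section.

THEOREM 2. *Suppose that each factor has $N$ levels, where $N$ is a power of $q$. Let $D$ be a divisible set of cells that involves at most $v$ levels of each factor. If $N\ge(qv)^C$, for a suitable $C$, then some family of runs covers every cell outside $D$ exactly once and covers no cell of $D$.*

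PROOF. We may assume that $D$ is nonempty. Call the levels involved in $D$, and the cells formed from them, *original*. We construct families $\mathcal P$ and $\mathcal N$, using additional levels, such that

$$\partial\mathcal P=D+\partial\mathcal N\le1. \tag{2}$$

By Lemma 3, $D=\sum\pm\,\partial R$, with at most $4^t(kv)^t$ terms, all on original levels. For each term, create levels used by no other term, and form a copy $\mathcal B(R)$ of the template with $R$ in the role of $z$. Let $\mathcal A(R)$ be an array on the same levels that contains $R$. Then

$$\partial R=\partial\mathcal B(R)-\partial(\mathcal A(R)\setminus\{R\}).$$

Substitution gives $D=\partial\mathcal P_1-\partial\mathcal N_1$, where $\mathcal P_1$ and $\mathcal N_1$ collect the runs with positive and negative signs. A cell that is not original occurs in at most one copy of the template, and so is covered at most once by $\mathcal N_1$. Original cells are covered only by near runs, and each near run covers exactly one of them.

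Since $D(e)\ge0$, each near run $B'\in\mathcal N_1$ can be paired with its own near run $B\in\mathcal P_1$ through the same original cell $e$. These runs come from different terms, so $B\cap B'=e$. For each pair, add fresh levels to those of $B\cup B'$ until each factor has $q$ levels. On these levels, choose arrays $\mathcal E$ and $\mathcal E'$ of strength $t$ with $B\in\mathcal E$ and $B'\in\mathcal E'$. Then

$$\partial B-\partial B'=\partial(\mathcal E'\setminus\{B'\})-\partial(\mathcal E\setminus\{B\}).$$

Making these substitutions gives $D=\partial\mathcal P-\partial\mathcal N$. Here, $\mathcal N$ consists of the runs of $\mathcal N_1$ that are not near runs, together with the families $\mathcal E\setminus\{B\}$.

The first part of $\mathcal N$ is a partial array and covers no original cell. Consider a cell covered by $\mathcal E\setminus\{B\}$. If it has a fresh level, no other part of $\mathcal N$ covers it. Otherwise, it lies in $B\cup B'$ and contains a level $y\in B'\setminus e$, so it is not original. By (T2), no other pair uses $y$. If $\mathcal N_1$ covers the cell, then the cell lies in the copy of the template containing $y$. It then has no level in $B\setminus e$, so it is a cell of $B'$, and $B'$ is the only run of $\mathcal N_1$ that covers it. Since $B'$ has been removed, (2) follows.

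Thus $\mathcal P$ is a partial array, and it has at most $4^t(kv)^t(w^t+k^tq^t)\le(qv)^C$ runs. By Theorem 1, it lies in an $OA(t,k,N)$. Replacing $\mathcal P$ by $\mathcal N$ uncovers exactly the cells of $D$, and a relabelling finishes the proof. □

**5. Construction of the ingredients.** From now on, $t\ge2$ and $k<q\le2k$, and the $\lambda_l$ are chosen in $GF(q)$. In this section, $S=\{1,\ldots,t\}$, $|a|\le t$ and $m\ge q^t$ is a power of $q$. The *weight* of a combination is its number of special levels. We cover the cells in order of decreasing weight.

DEFINITION 3. A *provisional $j$-ingredient* for $(m,a)$ is a family of runs of type at most $a$ and weight at least $j$ such that:

(a) every cell of type at most $a$ and weight at least $j$ is covered exactly once;

(b) the runs of weight greater than $j$ form a partial array.

If the whole family is a partial array, it is called a *$j$-ingredient*.

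A provisional $0$-ingredient is an ingredient. Deleting the runs of weight less than $j$ from an ingredient leaves a $j$-ingredient.

5.1. *The largest weight.* The induction starts from Example 1.

LEMMA 4. *An $|a|$-ingredient for $(m,a)$ exists.*

PROOF. There are at most $k^{|a|}\le m$ combinations $\tau$ of type $a$ consisting only of special levels. Assign distinct elements $\gamma_\tau\in GF(m)$ to them. Extend $\tau$ by the ordinary levels $g(\lambda_l)$, for every $g$ of the form $\gamma_\tau x^{t-|a|}+{}$(lower terms). Each cell containing $\tau$ is covered once. Two runs with the same $\tau$ share fewer than $t-|a|$ ordinary levels. Two runs with different $\tau$ share fewer than $|a|$ special levels and at most $t-|a|$ ordinary levels. Hence, the runs form a partial array. □

In Sections 5.2 and 5.3, we assume that $0\le j<|a|$ and that $(m,b)$-ingredients exist for all $b<a$. We use the fibers of Section 3, and call a monic polynomial $\beta$ of degree $t$ *full* if $h_a$ divides $\beta$. Let $T\le a$ be a type with $|T|=j$. The following facts are immediate from the definitions.

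(F1) If $\beta$ is full, $\deg c<t-j$ and $c(\mu_s)\ne0$ for all $s$, then $g=\beta+h_Tc$ is monic of degree $t$ and $b_g=T$.

(F2) If $\beta$ and $\beta'$ are full and $\beta+h_Tc=\beta'+h_Tc'$, then $c(\mu_s)=c'(\mu_s)$ whenever $T(s)<a(s)$. There is at least one such $s$.

(F3) Let $\tau$ consist of $j$ special levels and have type $T$. In an $(m,T)$-ingredient, the runs containing $\tau$ have no other special level, and their ordinary parts form an $OA(t-j,k-j,m)$.

5.2. *Covering the next weight.* We now apply Theorem 2 with strength $t-j$.

LEMMA 5. *If a $(j+1)$-ingredient for $(m,a)$ exists, then a provisional $j$-ingredient for $(mQ,a)$ exists for some power $Q$ of $q$ with $q^2\le Q\le(qm)^C$.*

PROOF. Let $r$ be the least power of $q$ with $r\ge(qm)^{C_0}$, where $C_0$ is a constant that serves in Theorem 2 for all strengths up to $t$. Put $Q=r^t$. Take the $\mu_s$ to be the $t$ conjugates of a generator of $GF(Q)$ over $GF(r)$. No nonzero polynomial over $GF(r)$ of degree less than $t$ vanishes at any $\mu_s$.

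Place the given $(j+1)$-ingredient in every full fiber. In each other fiber, place the runs of weight at least $j$ from an $(m,b_g)$-ingredient. By Lemma 1, this gives a partial array. It covers all the required cells except for some of weight $j$ in the full fibers.

Fix a combination $\tau$ of $j$ special levels, of type $T\le a$. Let $D_\tau$ be the set of combinations $e$ of $t-j$ ordinary levels, on the factors outside $\tau$, for which the given $(j+1)$-ingredient covers $\tau\cup e$. We claim that $D_\tau$ is divisible, for strength $t-j$ and $k-j$ factors.

Let $e'$ consist of $t-j-1$ ordinary levels, and let $\rho$ be the number of runs containing $\tau\cup e'$. Take any factor $l$ outside $\tau\cup e'$. These $\rho$ runs have distinct levels in factor $l$. The special level $s$ occurs among them exactly when $T(s)<a(s)$, since all cells of weight $j+1$ and type at most $a$ are covered. The number of ordinary levels that occur is therefore $\rho-|\{s:T(s)<a(s)\}|$. This does not depend on $l$, which proves the claim.

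Now fix a full $\beta$. For each factor $l$ outside $\tau$, put

$$Y_l=X\times\bigl(\beta(\lambda_l)+h_T(\lambda_l)\,GF(r)\bigr).$$

If $e$ consists of $t-j$ levels from the sets $Y_l$, then $\tau\cup e$ lies in the fiber of $\beta+h_Tc$ for exactly one $c$ over $GF(r)$ with $\deg c<t-j$. By (F1) and (F3), the runs containing $\tau$ in the fibers with $c\ne0$ have weight $j$. Among cells of weight at least $j$, they cover exactly those $\tau\cup e$ that lie outside the fiber of $\beta$. Delete these runs.

The cells $\tau\cup e$ that remain covered correspond to a copy of $D_\tau$, which involves at most $m$ levels of each $Y_l$. Since $|Y_l|=mr$, Theorem 2 gives runs on the sets $Y_l$ that cover every other $e$ exactly once. Adjoin $\tau$ to these runs and insert them.

By (F2), different pairs $(\tau,\beta)$ involve different runs and different cells of weight $j$. The change can therefore be made for all pairs at once. Runs of weight greater than $j$ are not altered, so the result is a provisional $j$-ingredient. □

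5.3. *Separation by disjoint subspaces.* The runs inserted in Lemma 5 may overlap in cells of weight less than $j$. To separate them, we move each run within its own subspace.

LEMMA 6. *Let $j\ge1$. If a provisional $j$-ingredient for $(m,a)$ exists, then a $j$-ingredient for $(mQ,a)$ exists for some power $Q$ of $q$ with $q^2\le Q\le(qm)^C$.*

PROOF. Let $\mathcal P$ be the set of runs of weight exactly $j$ in the provisional ingredient. Each covers a cell of weight $j$ that no other run covers, so $|\mathcal P|\le(qm)^C$.

For a set $I$ of $t-j+1$ factors and a type $U\le a$ with $|U|=j$, define

$$\phi_{I,U}(g)=\sum_{l\in I}\frac{g(\lambda_l)}{h_U(\lambda_l)\prod_{l'\in I\setminus\{l\}}(\lambda_l-\lambda_{l'})}.$$

This depends only on the values $g(\lambda_l)$, $l\in I$. By Lagrange's formula, $\phi_{I,U}(h_Up)=1$ for every monic $p$ of degree $t-j$. In particular,

$$\phi_{I,U}(g)=1\quad\text{if $g$ is monic of degree $t$ and $h_U$ divides $g$.} \tag{3}$$

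Choose distinct $\mu_s\in GF(Q)$ such that:

(i) $c(\mu_s)\ne0$ for all $s$ and all nonzero $c$ over $GF(q)$ with $\deg c<t$;

(ii) $\phi_{I,U}(h_Tp)\ne0$ for all $I$, all types $T,U\le a$ of size $j$ and all monic $p$ over $GF(q)$ of degree $t-j$.

The expression in (ii) is a nonzero rational function of the $\mu_s$, because it equals $1$ when they are all set equal. After denominators are cleared, all the requirements amount to the nonvanishing of one nonzero polynomial of degree at most $q^C$. They can therefore be met when $Q>q^C$. Note that (i) keeps the $\mu_s$ outside $GF(q)$.

Let $\Lambda$ consist of the values in (ii) and the ratios $c'(\mu_s)/c(\mu_s)$, with $c,c'$ as in (i). Then $|\Lambda|\le q^C$. If also $Q>2|\mathcal P||\Lambda|+1$, we can successively choose nonzero elements $\omega_P\in GF(Q)$, $P\in\mathcal P$, such that

$$\omega_P/\omega_{P'}\notin\Lambda\qquad\text{for all }P\ne P'. \tag{4}$$

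Take $Q\ge q^2$ to be the least power of $q$ that meets these bounds. By (4), for each $s$ the subspaces

$$V_{P,s}=\{\omega_Pc(\mu_s):c\in GF(q)[x],\ \deg c<t\},\qquad P\in\mathcal P,$$

meet pairwise only in zero.

Let $P\in\mathcal P$ have special part $\tau$, type $T$ and ordinary levels $P_l$. For full $\beta$ and $c\in GF(q)[x]$, let $P[\beta,c]$ be the run with special part $\tau$ and ordinary levels

$$\bigl(P_l,\ \beta(\lambda_l)+\omega_Ph_T(\lambda_l)c(\lambda_l)\bigr).$$

If $c\ne0$ and $\deg c<t-j$, this run lies in the fiber of $g=\beta+\omega_Ph_Tc$, and $b_g=T$ by (F1). Distinct triples $(P,\beta,c)$ give distinct polynomials $g$. Indeed, $g$ determines $T$, and by (F2) it determines $\omega_Pc(\mu_s)$ for a suitable $s$. The subspaces $V_{P,s}$ are disjoint, so this nonzero value determines $P$. It then determines $c$, by (i), and hence $\beta$.

Place the provisional ingredient in every full fiber, so that the fiber of $\beta$ contains the runs $P[\beta,0]$. In each other fiber, place the runs of weight at least $j$ from an $(m,b_g)$-ingredient. By (F3) and the previous paragraph, we may relabel the ordinary levels in these fibers so that every $P[\beta,c]$ with $\deg c<t-j$ is present.

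For each $P$ and $\beta$, now make the replacement

$$\{P[\beta,c]:\deg c<t-j\}\ \longrightarrow\ \{P[\beta,p]:p\text{ monic of degree }t-j\}.$$

By Example 1, the two families cover the same cells of weight $j$. Thus, each required cell is still covered exactly once. The retained runs form a partial array, because all copies of $\mathcal P$ have left the full fibers.

Suppose that a new run $P[\beta,p]$ shares a cell with another run $R$. The cell has weight less than $j$. Hence, the two runs have the same ordinary levels on some set $I$ of $t-j+1$ factors. There are three cases.

(a) The run $R$ is retained, and lies in the fiber of $g$, say. Since $R$ has weight at least $j$, some $h_U$ with $U\le a$ and $|U|=j$ divides $g$. Applying $\phi_{I,U}$ and using (3) gives $1+\omega_P\phi_{I,U}(h_Tp)=1$, contrary to (ii).

(b) We have $R=P'[\beta',p']$, where $P'\ne P$ has type $T'$. Applying $\phi_{I,T}$ gives $\omega_P=\omega_{P'}\phi_{I,T}(h_{T'}p')$, contrary to (4).

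(c) We have $R=P[\beta',p']$. The polynomial $\beta-\beta'+\omega_Ph_T(p-p')$ has degree less than $t$, is divisible by $h_T$ and vanishes at $t-j+1$ of the $\lambda_l$. It is therefore zero. By (F2) and (i), $p=p'$, and so $\beta=\beta'$. Thus $R$ is not a different run.

All three cases are impossible, so the family is a partial array. □

The three lemmas combine to give the ingredients required in Section 3.

THEOREM 3. *There is a power $m_0\le q^C$ of $q$ such that $(m,a)$-ingredients exist for all types with $|a|\le t$ and all powers $m\ge m_0$ of $q$.*

PROOF. List the types on $\{1,\ldots,t\}$ with $|a|\le t$ in order of nondecreasing size, and start with $m=q^t$. Suppose that all types before $a$ have ingredients for the current $m$. By Lemma 1, this remains true when $m$ is multiplied by any power of $q$ that is at least $q^2$.

Lemma 4 supplies an $|a|$-ingredient. For $j=|a|-1,\ldots,1$ in turn, apply Lemma 5 and then Lemma 6. Finally, if $a\ne0$, apply Lemma 5 with $j=0$. This produces an ingredient of type $a$.

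Each application multiplies $m$ by at most $(qm)^C$, and the total number of applications depends only on $t$. The final value of $m$ is therefore at most $q^C$. By Lemma 1, we may take $m_0$ to be $q^2$ times this value. □

**6. Arbitrary numbers of levels.** So far, the number of ordinary levels has been a power of $q$. To reach every $n$, we use the following theorem of Baker, Harman and Pintz (2001): there is a constant $y_0$ such that $[y-y^{0.525},y]$ contains a prime for all $y\ge y_0$.

THEOREM 4. *For each $t\ge2$, there is a constant $C$ such that the following hold for all $k>t$.*

(a) *An $OA(t,k,n)$ exists for every integer $n\ge k^C$.*

(b) *Every partial array with $M\ge1$ runs is contained in an $OA(t,k,n)$ for every integer $n\ge(kM)^C$.*

PROOF. Part (a) is the case $M=1$ of part (b). Let $m$ be the least power of $q$ with $m\ge m_0$ and $m>kM^2w$. Since $q\le2k$, the number $m$ is at most a fixed power of $kM$. For suitable $C$, the hypothesis on $n$ therefore gives

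$$y=n/m\ge\max\{y_0,(4m)^3\}.$$

Choose a prime $Q\in[y-y^{0.525},y]$, and put $u=n-mQ$. Then

$$0\le u\le my^{0.525}\le y/4,\qquad k\le y/4,\qquad Q\ge y/2.$$

Hence $Q\ge k+u$.

Apply Lemma 1 with $u$ symbols and with $a(s)=t$ for all $s$. Each type $b_g$ has size at most $t$, so after the symbols are renamed, Theorem 3 provides an ingredient for every fiber. The result is an $OA(t,k,mQ+u)$, and $mQ+u=n$.

The polynomial $g=(x-\lambda_1)^t$ has $b_g=0$, so its fiber may be filled with any $OA(t,k,m)$. By Theorem 1, we may choose one that contains the given partial array. □

The runs in $\mathbb Z_n^{t+1}$ with sum zero show that $f(n,t)\ge t+1\ge3$ for all $n\ge2$. Theorem 4(a) then gives

$$f(n,t)\ge\max\{3,\lfloor n^{1/C}\rfloor\}\ge n^{1/(2C)},$$

which is (1). In the language of coding theory, every alphabet of size $n\ge k^C$ admits a code of length $k$ with $n^t$ words and minimum distance $k-t+1$.

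Part (b) concerns an embedding problem whose strength-two case has been studied by, among others, Barber et al. (2017) and Donovan, Grannell and Yazıcı (2020). The exponent in (b) does not depend on the number of factors.

**7. Concluding remarks.** We have shown that, at every fixed strength, an orthogonal array of index unity can accommodate a number of factors that is a power of the number of levels, with no arithmetic condition on that number. Lemma 1 reduces the problem to a bounded list of ingredients. Theorem 2 supplies the missing runs at each weight, and the disjoint subspaces of Lemma 6 keep these runs apart.

No attempt has been made to optimize $c(t)$. The value given by the proof decreases rapidly with $t$, and for $t=2$ it is much weaker than the known exponents. Two questions remain open: whether, for $n$ large in terms of $t$, the exponent can be taken independent of $t$, and whether $f(n,t)=n^{1-o(1)}$.
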